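# Homotopy implies isotopy for handlebodies in the 4-sphere

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify handlebodies of genus $g\ge 2$ in the 4-sphere up to topological isotopy rel. boundary. Two of them are isotopic exactly when they are homotopic in the complement of their common boundary, and this is decided by their compressing curves and a pair of subgroups of $\pi_2$. For solid tori, each homotopy class contains at most four isotopy classes. For 3-balls there are infinitely many, by work of Budney and Gabai.

The classification follows from a computation of the topological mapping class group of the exterior of an unknotted surface. In genus at least two, it is a congruence subgroup of a unitary group over $\mathbb Z[t^{\pm1}]$.

## 1. Introduction

Budney and Gabai [BG1] discovered that the unknotted 2-sphere in $S^4$ bounds infinitely many 3-balls, no two isotopic rel. boundary. They later showed that this happens in the topological category too [BG2]. They predicted that handlebodies of every genus can be knotted. Hughes, Kim and Miller [HKM] confirmed this for $g\ge2$, and Kim, Nahm and Tatsuoka [KNT] finished the problem with explicit infinite families for all $g\geq 1$.

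These examples are of two kinds. The knotted balls are all homotopic and are detected with configuration spaces, whereas the handlebodies of [KNT] are detected by the homology of covering spaces. One would like to know all knotted handlebodies, and in particular whether knotting of the first kind occurs in positive genus. In this paper, we answer both questions in the topological category for $g\ge2$.

**Theorem 1.1** (Homotopy implies isotopy). *Let $H_0,H_1\subset S^4$ be locally flat handlebodies of genus $g\ge2$ with the same boundary $K$. The following are equivalent.*

1. *$H_0$ and $H_1$ are topologically isotopic rel. $K$.*
2. *$H_0$ and $H_1$ are homotopic.*
3. *The same curves on $K$ bound disks in $H_0$ and in $H_1$, and the two handlebodies have the same lattice pair.*

**Definition 1.2** (Homotopy and lattice pairs). We call $H_0$ and $H_1$ *homotopic* if the inclusion of $H_0$ is homotopic rel. $K$ to a homeomorphism onto $H_1$, through maps sending the interior of $H_0$ into $S^4\setminus K$.

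The group $\pi_1(S^4\setminus K)$ is infinite cyclic, with generator $t$. A lift of the interior of $H_i$ cuts the universal cover into a positive and a negative half. Let $P_+,P_-\subset\pi_2(S^4\setminus K)$ be the images of their second homology groups. The *lattice pair* of $H_i$ is $(P_+,P_-)$, up to simultaneous multiplication by a power of $t$.

### 1.1. Mapping class groups

Let $Z_g$ be the exterior of the unknotted genus $g$ surface, and put $\Lambda=\mathbb Z[t^{\pm1}]$. The $\Lambda$-module $\pi_2(Z_g)$ has a basis of embedded spheres $e_1,f_1,\dots,e_g,f_g$ with equivariant intersection numbers
$$\lambda(e_i,f_j)=(1-t)\delta_{ij},\qquad \lambda(e_i,e_j)=\lambda(f_i,f_j)=0.$$
Here $e_i$ misses the standard handlebody $H$, and $f_i$ meets it in a core circle. Let $\Gamma_g$ be the group of isometries of $\lambda$ that are congruent to the identity modulo $1-t$. We write $\mathcal M(X)$ for the group of isotopy classes of homeomorphisms of $X$ rel. $\partial$.

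**Theorem 1.3** (Mapping class group). *For $g\ge2$, the action on $\pi_2$ is an isomorphism $\mathcal M(Z_g)\cong\Gamma_g$. For $g=1$ it is onto, and its kernel is a quotient of $(\mathbb Z/2)^2$.*

Surjectivity is due to Conway and Powell [CP]; our contribution is the kernel. For $g=0$ the kernel is infinitely generated [BG2].

Let $\Delta_g\subset\Gamma_g$ be generated by the scalar $t$ and the maps
$$e_i\mapsto e_i,\qquad f_i\mapsto f_i+(1-t^{-1})\sum_j n_{ij}e_j,$$
where $(n_{ij})$ is a skew-symmetric integer matrix.

**Corollary 1.4** (Classification). *For $g\ge2$, the isotopy classes rel. $\partial$ of handlebodies with the same boundary and compressing curves as $H$ are in bijection with $\Gamma_g/\Delta_g$. For $g=1$ they map onto $\Gamma_1/\Delta_1$ with fibers of size at most four, and each homotopy class lies in one fiber.*

**Corollary 1.5** (Knotted balls do not survive stabilization). *Any two locally flat 3-balls in $S^4$ with the same boundary become topologically isotopic rel. $\partial$ after boundary sum with a small standard handlebody of genus two.*

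**Remark 1.6** (Comparison with earlier work). In the simply connected case, topological mapping class groups were computed by Perron [Per] and Quinn [Q] (see also [GGHKP]), and by Orson and Powell [OP] when there is boundary. For closed manifolds with fundamental group $\mathbb Z$, Stong and Wang [SW] classified homeomorphisms up to pseudo-isotopy. The results up to isotopy that we know of for infinite fundamental groups are lower bounds; see [BG2] and the account in [Cha].

**Remark 1.7** (What is not proved). Our isotopies are topological, even when the handlebodies are smooth. We also do not decide whether the finite kernel in genus one is trivial.

### 1.2. Methods

By surgery theory and a theorem of Gabai [Gab], a homeomorphism of $Z_g$ acting trivially on $\pi_2$ becomes isotopic to the identity after connected sum with copies of $S^2\times S^2$. The work is to remove these summands. Following Quinn [Q], this reduces to comparing two systems of Whitney disks for one pair of spheres $A,B$. The new difficulty is that the intersection points carry elements of $\pi_1$.

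Our main idea is to put a torus summand of the surface *inside the normal bundle of $B$*. There it can produce any prescribed group elements, while $A$, $B$ and one Whitney system remain a standard picture in the simply connected manifold $S^2\times S^2$. In this model, the two systems turn out to differ only by barbell diffeomorphisms with an unknotted cuff. A second torus summand kills those.

### 1.3. Organization

Section 2 treats barbells with an unknotted cuff. Section 3 introduces Whitney systems and the model, and Section 4 removes the $S^2\times S^2$ summands. Section 5 proves the results above. Appendix A contains three lemmas on Whitney moves, and Appendix B constructs the stable isotopy.

### 1.4. Conventions

Manifolds are oriented, homeomorphisms preserve orientation, and embeddings are locally flat. Isotopies are topological unless called smooth. A homeomorphism is *trivial* if it is isotopic to the identity rel. $\partial$. We write $N(\cdot)$ and $\mathring N(\cdot)$ for closed and open regular neighborhoods, and $M_S$ for surgery on a framed 2-sphere $S\subset M$. Our convention is $\lambda(x,y)=\sum_w (x\cdot wy)\,w$.

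We freely use existence and uniqueness of normal bundles, transversality, and the fact that homotopic arcs or circles in a 4-manifold are isotopic [FQ, Chapters 8 and 9]. We also use isotopy extension [EK], the topological Schoenflies theorem and the Alexander trick.

Throughout,
$$X=X_{g,r}:=Z_g\,\#\,r(S^2\times S^2),\qquad g\ge1,\ r\ge0.$$
We extend the basis $e_i,f_i$ by the factor spheres of the summands. So $\lambda(e_i,f_i)=1$ for $i>g$, and spheres with different indices are disjoint.

## 2. Barbell diffeomorphisms and spins

A *barbell* consists of disjoint framed spheres $S_1,S_2$, the *cuffs*, and an arc joining them, the *bar*. It determines a diffeomorphism $\beta(S_1,S_2)$, whose isotopy class depends only on the oriented cuffs and the homotopy class of the bar in their complement [BG1, Section 5]. This diffeomorphism tubes a surface, at each intersection with one cuff, along the bar to a parallel copy of the other cuff [KNT, Lemma 2.3]. On $\pi_2$ it therefore acts by
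$$x\mapsto x+\lambda(x,S_1)S_2-\lambda(x,S_2)S_1.\tag{2.1}$$

The *variation* of $\psi\in\mathcal M(C)$ is the map $H_2(C,\partial C)\to H_2(C)$ given by $c\mapsto\psi c-c$. We use the following case of [OP, Theorem A].

**(OP)** *The variation identifies $\mathcal M(\natural^n S^2\times D^2)$ with the additive group of skew-symmetric $n\times n$ integer matrices.*

This has two consequences. First, a homeomorphism supported in $S^2\times D^2$ is trivial. In particular, a barbell map is trivial if one cuff bounds a 3-ball whose interior misses the barbell. Second, barbell maps are *additive*. If $S_2$ is obtained by tubing disjoint framed spheres $T_j$ along a tree of arcs, then $\beta(S_1,S_2)=\prod_j\beta(S_1,T_j)$, with bars following the tree.

**Definition 2.1** (Spins). Let $G$ be a smooth framed sphere in a smooth 4-manifold $M$. A *$G$-spin* is a diffeomorphism of $M$ that fixes $N(G)\cup\partial M$ and becomes smoothly trivial in $M_G$. Equivalently, it is the monodromy of a loop of embeddings of the dual $S^1\times D^3$ in $M_G$.

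Let $\mathcal S(X)\subset\mathcal M(X)$ be the subgroup of classes of $U$-spins, where $U$ is a smoothly unknotted sphere. It does not depend on $U$.

Such diffeomorphisms were studied in [BG1] and [Gay]. The first part of the next lemma is the light bulb trick of Kosanović and Teichner [KT].

**Lemma 2.2.** *Let $M=M^+\natural(S^2\times D^2)$ be smooth, and regard $M^+$ as $M$ with a 3-handle attached. Let $V=\mathrm{pt}\times D^2$ and $G=S^2\times\mathrm{pt}$.*

1. *Every disk $W$ with the same framed boundary as $V$ equals $\psi(V)$ for some $\psi$ in the kernel of $\mathcal M(M)\to\mathcal M(M^+)$.*
2. *Every element of this kernel is represented by a $G$-spin.*

*Proof.* The union of the 3-handle with a thickening of $V$, or of $W$, is a 4-ball meeting $\partial M^+$ in a 3-ball. These two embeddings of the 4-ball agree on the 3-handle and on that 3-ball. Shrinking both into a collar shows that they are isotopic rel. $\partial M^+$, and isotopy extension gives (1). If $W$ is smooth, the resulting map is a $G$-spin.

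Now let $\psi$ lie in the kernel. A disk with a geometric dual sphere in the boundary is isotopic to a smooth disk [CK, Corollary A]. So $\psi(V)$ is isotopic to $\psi'(V)$ for a $G$-spin $\psi'$ in the kernel. We can isotope $\psi'^{-1}\psi$ to be supported in $M\setminus\mathring N(V)$. The inclusion of this submanifold in $M^+$ is isotopic to a homeomorphism, so $\psi'^{-1}\psi$ is trivial. ∎

**Proposition 2.3.** *If $g+r\ge2$, then $\mathcal S(X_{g,r})$ is trivial. The group $\mathcal S(Z_1)$ is a quotient of $(\mathbb Z/2)^2$ and is invariant under conjugation by every homeomorphism of $Z_1$.*

*Proof.* Put $U$, and a 3-ball it bounds, in a collar of $\partial X$. We have $X_U=X\#(S^1\times S^3)$. Its fundamental group $F$ is free on $t$ and the dual circle $s$. The module $\pi_2(X_U)$ is free over $\mathbb Z[F]$ on the $e_i$ and $f_i$.

*Step 1: generators.* Loops that only rotate the dual circle or its framing have monodromy supported near $U$, hence in a 4-ball. So we may work with loops of unframed circles.

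A generic null-homotopy of such a loop passes through immersed circles, with finitely many double points in total. The small loop around a double point spins one arc around another, which is the definition of the barbell map. Thus null-homotopic loops have monodromy generated by barbells
$$\delta(w)=\beta(U_1,U_2),$$
where $U_1,U_2\subset\partial N(U)$ are parallel copies of $U$, and the bar lies outside $N(U)$ and represents $w\in F$.

*Step 2: every $\delta(w)$ is trivial.* Rotating both cuffs around $U$ gives $\delta(sws^{-1})=\delta(w)$.

Let $\beta_0=\beta(U_1,e_1)$, with bar missing the interior of a 3-ball bounded by $U_1$. It is trivial. Let $\beta_1=\beta(f_1,U_2)$, with any bar outside $N(U)$ that is disjoint from the first barbell.

The spheres $e_1,f_1$ meet in two points of opposite sign whose group elements differ by $t$. So $\beta_1$ tubes $e_1$ to two oppositely oriented copies of $U_2$, while fixing $U_1$ and the first bar. Additivity applied to the trivial barbell $\beta_1\beta_0\beta_1^{-1}$ gives $\delta(tw)=\delta(w)$. Here $w$ is arbitrary, since the bar of $\beta_1$ is.

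These two relations delete the letters $t^{\pm1}$ from any word, one at a time. Finally, $\delta(s^n)$ is supported in a 4-ball.

*Step 3: a homomorphism on $\pi_2$.* Monodromy now factors through $\pi_1$ of the free loop space of $X_U$. That group is generated by the rotation of the circle and the image of $\pi_2(X_U)/(1-s)$. We obtain a surjection
$$\sigma\colon\pi_2(X_U)\to\mathcal S(X).$$
In particular $\mathcal S(X)$ is abelian, and we write it additively. For a basis sphere $\Sigma$, the class $\sigma(w\Sigma)$ is, up to a fixed sign, the barbell $\beta(U,\Sigma)$ with bar $w$. Hence
$$\sigma(sx)=\sigma(x),\qquad \sigma(t^a\Sigma)=0.\tag{2.2}$$
If $\gamma$ is a diffeomorphism fixing $N(U)\cup\partial X$, then $\sigma(\gamma_*x)$ is conjugate to $\sigma(x)$. So $\gamma_*$ preserves $\ker\sigma$.

*Step 4: the case $g+r\ge2$.* Given $\Sigma$, choose a pair $e_j,f_j$ with a different index. Apply $\beta(f_j,\Sigma)$, with bar $w$, to $e_j\in\ker\sigma$. By (2.1), we get $\sigma(\lambda(e_j,f_j)w\Sigma)=0$ for all $w$. Whether $\lambda(e_j,f_j)$ is $1$ or $1-t$, this and (2.2) give $\sigma=0$.

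*Step 5: the case $X=Z_1$.* Put $\varphi(w)=\sigma(we_1)$. Let $\rho$ be the twist in a collar of $\partial X$ that rotates once along the meridian, with $U$ lying between this collar and $\partial X$. It is central in $\mathcal M(X)$ and takes $we_1$ to $wt^{\pm1}e_1$. So $\varphi(wt)=\varphi(w)$.

Each letter $s^{\pm1}$ of a word $w$ is a point where the bar crosses the 3-ball bounded by $U$. Shrinking the ball expresses $U$ as a tubed sum of small spheres around these points. By additivity,
$$\varphi(w)=\sum_i\varphi(t^{a_i}s^{\epsilon_i}).$$
Here $s^{\epsilon_i}$ is the $i$th such letter, and $a_i$ is the total exponent of $t$ preceding it. Put $\ell(a)=\varphi(t^as)$. Then $\ell(0)=0$, and the word $t^ass^{-1}$ shows that $\varphi(t^as^{-1})=-\ell(a)$.

Apply the barbell on two parallel copies of $e_1$, with bar $w$, to $t^af_1\in\ker\sigma$. By (2.1), the difference $\varphi(t^aw)-\varphi(t^aw^{-1})$ is independent of $a$. For $w=t^bs$ this says
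$$\ell(a+b)+\ell(a)=\ell(b).$$
So $2\ell=0$ and $\ell$ is additive. The same holds with $e_1$ and $f_1$ exchanged. Thus $\mathcal S(Z_1)$ is generated by two elements of order at most two.

*Step 6: invariance.* Let $\chi$ be a homeomorphism of $Z_1$. We may assume it is smooth on a collar containing $U$, its 3-ball, and a short arc from $U$ to the boundary. The exterior $M$ of $U$ and this arc has the form in Lemma 2.2.

Each $\sigma(x)$ comes from a loop that is constant near the arc, and so from the kernel of $\mathcal M(M)\to\mathcal M(M^+)$. Its conjugate by $\chi$ comes from the corresponding kernel for $\chi(U)$. By Lemma 2.2(2), the conjugate lies in $\mathcal S(Z_1)$. ∎

Consequently $\mathcal S$ is defined for every manifold homeomorphic to $X$. For homeomorphisms $h,h'$ between two such manifolds that agree on the boundary, we write $h\equiv h'$ if $h'h^{-1}\in\mathcal S$.

## 3. Whitney systems

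Let $Y\cong X\#(S^2\times S^2)$. A *configuration* is a pair of transverse spheres $A,B\subset Y$, where $B$ is one factor of the last summand and $A$ is isotopic to the other. We normalize $\lambda(A,B)=1$. An intersection point contributing $\pm t^k$ has *label* $k$.

### 3.1. The homeomorphism of a Whitney system

Since $A$ has a geometric dual, a thin neighborhood of $A$ becomes a subset of a 4-ball in $Y_A$. Homeomorphisms supported there are trivial. Hence a homeomorphism $\psi\colon(Y,A)\to(Y,A')$ induces a well-defined isotopy class $\psi_A\colon Y_A\to Y_{A'}$, agreeing with $\psi$ away from $A$.

This class is unchanged by isotopies of pairs. Indeed, by isotopy extension, such an isotopy is a composite of one supported near $A$ and one that is constant near $A$. In particular, an isotopy from $A$ to $A'$ induces a class $Y_A\to Y_{A'}$, which we call its *transport*.

**Definition 3.1.** A *complete system* $\mathcal V=(V_1,\dots,V_n)$ is a family of disjoint framed embedded Whitney disks, with interiors disjoint from $A\cup B$, pairing all but one of the intersection points.

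The Whitney moves take $A$ to a sphere $A_{\mathcal V}$ meeting $B$ once. Surgery on either sphere turns $N(A_{\mathcal V}\cup B)$ into a 4-ball, which identifies $Y_{A_{\mathcal V}}$ with $Y_B$. Composing with transport gives
$$h_{\mathcal V}\colon Y_A\to Y_B.$$

Exchanging the roles of $A$ and $B$ inverts $h_{\mathcal V}$. For a homeomorphism $\psi$ of $(Y,A,B)$ rel. $\partial$, we have
$$h_{\psi\mathcal V}=\psi_B\,h_{\mathcal V}\,\psi_A^{-1}.\tag{3.1}$$

The complement of $A\cup B\cup\mathcal V$ is the complement of $A_{\mathcal V}\cup B$ and $n$ arcs, so it has fundamental group $\mathbb Z$. The same is then true for the complement of $A\cup B$ and any subfamily of $\mathcal V$.

We also note that
$$\text{the meridians }\mu_A,\mu_B\text{ are null-homologous in }\partial N(A\cup B).\tag{3.2}$$
Indeed, a punctured parallel copy of $B$ has boundary homologous to $(A\cdot B)\mu_A=\mu_A$, and likewise for $\mu_B$.

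**Lemma 3.2.** *Up to homeomorphism, $(Y,A,B,\mathcal V)$ is determined by $X$ and the labels of the disks.*

*Proof.* The triple $(Y,A_{\mathcal V},B)$ is standard. We recover $A$ and $\mathcal V$ by finger moves along $n$ arcs. The labels determine the homotopy classes of these arcs, and so their isotopy classes.

A finger along an arc is specified by a unit normal field, which is prescribed at the end on $A$ and tangent to $B$ at the other end. This field is unique up to homotopy, since $\pi_1(S^2,S^1)$ is trivial. ∎

### 3.2. The model

Let $Y^0=S^2\times S^2$. Let $B$ be one factor, and let $A$ be obtained from the other by $n$ finger moves. Denote the resulting Whitney disks by $\mathcal V$, their arcs on $B$ by $\eta_i$, and the unpaired point by $p_0$. Choose $N(B)=B\times D^2$ so that $A$ meets it in fibers and $V_i$ meets it in $\eta_i\times[0,1]$.

Choose a disk $D\subset B$ whose boundary misses $p_0$ and the $\eta_i$, and put $\Omega=D\times[\varepsilon,1]$. Polar coordinates give an embedding
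$$\Omega\times S^1\subset N(B)\setminus B.$$

Let $\kappa$ be an unknot in the interior of the 3-ball $\Omega$ whose projection to $D$ misses $p_0,\eta_1,\dots,\eta_n$. Let $k_0,k_1,\dots,k_n$ be its winding numbers around these sets. They are zero for the sets outside $D$. They can be chosen freely for the sets inside $D$, because every generic plane curve is the projection of an unknot.

Let $d\subset\Omega$ be a spanning disk for $\kappa$. The torus $\kappa\times S^1$ bounds the solid torus $d\times S^1$, so it is unknotted in $Y^0_B=S^4$. Let $K$ be its connected sum with a small unknotted surface of genus $g-1$. Remove $\mathring N(K)$ from $Y^0$, and add $r$ copies of $S^2\times S^2$ close to $K$. The result is a configuration $(Y,A,B)$ with complete system $\mathcal V$.

A loop in $A\cup B$ that changes sheets at $p_0$ and at a corner of $V_i$ meets $\Omega\times S^1$ only in radial segments. With a suitable orientation, its intersection number with $d\times S^1$ is $k_i-k_0$. So
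$$V_i\text{ has label }k_i-k_0.$$
By Lemma 3.2, every configuration with a complete system is homeomorphic to such a model. We may use any $D$ and $\kappa$ that give the correct labels.

## 4. Removing an $S^2\times S^2$ summand

We show that $h_{\mathcal V}$ is independent of $\mathcal V$ modulo $\mathcal S$. We treat first the interior of a disk and then its boundary.

### 4.1. Changing the interior of a Whitney disk

Fix a complete system $\mathcal V$ with $n\ge1$, and let $E=Y\setminus\mathring N(A\cup B)$.

**Lemma 4.1.** *There is a smooth structure on $Y$, making $A,B,\mathcal V$ smooth and $Y_A,Y_B$ diffeomorphic to $X$, with the following properties.*

1. *The exterior $E'$ of some arc in $E$ is obtained by attaching 2-handles to*
$$E_1=(S^1\times B^3)\,\natural\,(S^2\times D^2).$$
*The disk $V_1\cap E'$ is $\mathrm{pt}\times D^2$, and it misses the attaching regions.*
2. *The sphere $G=S^2\times\mathrm{pt}$ is smoothly unknotted in both $Y_A$ and $Y_B$.*

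*Proof.* First let $n=1$. In a chart of $Y^0$ with coordinates $(x,y,u,v)$, take
$$B=\{y=u=0\},\qquad A=\{y=x^3-x,\ v=0\}.$$
The intersection points $p_0,p_1,p_2$ lie at $x=-1,0,1$. The two bounded regions in the $(x,y)$-plane are Whitney disks: $V_0$ pairs $p_0,p_1$, and $V_1$ pairs $p_1,p_2$.

Let $E^0=Y^0\setminus\mathring N(A\cup B)$. The Whitney move on $V_0$ shows that $E^0\setminus\mathring N(V_0)$ is the exterior of an arc in a 4-ball, with $V_1$ a half-disk between that arc and the boundary. Thus
$$E^0=(S^2\times D^2)\cup(\text{a 2-handle with cocore }V_0),\qquad V_1=\mathrm{pt}\times D^2.$$
The sphere $G$ is a meridian of the arc, so it is unknotted in the 4-spheres $Y^0_A$ and $Y^0_B$.

Now build the model with $D$ a small disk around $p_0$. Let $J$ be the solid torus $\Omega\setminus\mathring N(A)$. Let $O\subset\partial J$ be the annulus lying in $(\partial D\times[\varepsilon,1])\cup(D\times1)$. Then $J\times S^1$ is a partial boundary collar of $E^0$, with frontier $O\times S^1$, and it misses $V_1$. Deleting it leaves a copy of $E^0$, in which we take $G$ to lie.

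View $J$ as the exterior of an unknot $\kappa'\subset S^3$ whose meridian is the core of $O$. Choose $\kappa$ so that $\kappa\cup\kappa'$ is a two-bridge link with the required linking number. Then $\kappa$ is unknotted in $\Omega$. The bridge decomposition builds $J\setminus\mathring N(\kappa)$ from $O\times I$ with one 1-handle and one 2-handle.

Taking the product with $S^1$, we see that for $X=Z_1$ the manifold $E$ is obtained from a copy of $E^0$ by adding one 1-handle, two 2-handles and one 3-handle, all away from $V_1$. Each further unit of genus, and each $S^2\times S^2$ summand, adds two 2-handles. Deleting the cocore arc of the 3-handle proves (1).

In $Y^0_B$, the surface and the summands lie in $\Omega\times S^1$, a tubular neighborhood of $\mu_B$. In $Y^0_A$, they lie in $(D\times D^2)\setminus\mathring N(A)$, a tubular neighborhood of $\mu_A$. Both neighborhoods miss $G$. By (3.2), their cores are trivial in $\pi_1(S^4\setminus G)\cong\mathbb Z$. So each lies in a smooth 4-ball disjoint from $G$, which proves (2).

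For general $n$, perform the Whitney moves on $V_2,\dots,V_n$, apply the case $n=1$, and restore the fingers smoothly. Restoring a finger removes an arc from the exterior and adds a 2-handle with cocore $V_j$. The arcs can be taken to lie in $E'\setminus\mathring N(V_1)$. That manifold has connected boundary carrying $\pi_1$, so the arcs are boundary parallel. Removing them therefore amounts to attaching further 2-handles. ∎

**Proposition 4.2.** *Let $\mathcal W$ be another complete system, and suppose $W_1$ agrees with $V_1$ near its boundary. Then there is a homeomorphism $\psi$ of $Y$, fixing $N(A\cup B)\cup\partial Y$, with $\psi(V_1)=W_1$ and $\psi_A,\psi_B\in\mathcal S$.*

*Proof.* By general position, $W_1$ misses the arc of Lemma 4.1, so we work in $E'$. Let $C_1,\dots,C_m$ be the cocores of the 2-handles added to $E_1$. Our aim is to move $W_1$ off them.

The composite
$$\pi_1(E_1\setminus G)\to\pi_1(E'\setminus G)\to\pi_1(Y_B\setminus G)$$
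is onto, by the handle structure and general position. Its source and target are free of rank two, so it is an isomorphism. Hence the attaching circles are null-homotopic in $E_1\setminus G$. It follows that $\pi_2(E')$ has a $\Lambda$-basis $G,x_1,\dots,x_m$, represented in the complement of $G$, with $\lambda(x_i,C_j)=\delta_{ij}$.

Let $x$ be a $\Lambda$-combination of the $x_j$. In $E'_G$, sweep an arc of the dual circle around $x$. Generically this is a loop of embeddings, and it gives a $G$-spin $\psi_x$.

In $H_2(E'_G;\Lambda)$, the map $\psi_x$ acts as the identity. The track of the punctured disk $V_1$ shows that $\psi_xV_1-V_1=\pm x$ there. The disks $C_j$ lie in $E'_G$, and the closed class $W_1-V_1$ is represented away from $G$. Therefore
$$\lambda(\psi_xW_1,C_j)=\lambda(W_1,C_j)\pm\lambda(x,C_j).$$
Choose $x$ so that these numbers all vanish, and put $W=\psi_xW_1$.

The complement of $W$ in $E'$ has fundamental group $\mathbb Z$, and so does the complement of $\bigcup C_j$. The number $\lambda(G,W)$ is a unit and $\lambda(G,C_j)=0$. So combinations of $G$ and the $x_j$ give algebraic duals to $W,C_1,\dots,C_m$. By Lemma A.2, we can isotope $W$ off the $C_j$, and hence into $E_1$.

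By Lemma 2.2, $W$ is then isotopic to the image of $V_1$ under a $G$-spin. Thus $W_1=\psi(V_1)$, where $\psi$ is isotopic in $E'$ to a $G$-spin. Lemma 4.1(2) gives $\psi_A,\psi_B\in\mathcal S$. ∎

### 4.2. Changing the boundaries

An *elementary half twist* for $\mathcal V$ is a half twist of $B$ along an arc joining two intersection points of the same sign and label. The interior of the arc must miss $A$ and the arcs $\eta_i$.

**Proposition 4.3.** *Let $\tau$ be the identity of $B$ or an elementary half twist for $\mathcal V$. Let $\mathcal W$ be a complete system whose arcs on $B$ are the $\tau(\eta_i)$. Then there is a homeomorphism $\psi$ of $(Y,A,B)$ rel. $\partial$ such that $\psi\mathcal V$ and $\mathcal W$ agree near their boundaries, and $\psi_A,\psi_B$ are trivial.*

*Proof.* Put $(Y,A,B,\mathcal V)$ in model form with $D$ disjoint from the support of $\tau$. For a half twist between points of label $k$, take $D$ to be the complement of a disk around the twisting arc and the $\eta_i$ that touch it. Use the labels minus $k$ as winding numbers.

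*Construction of $\psi$.* We first work in $Y^0$, ignoring $K$. By Lemma A.1, there is a complete system $\mathcal W^0$ in $Y^0$ that agrees with $\mathcal W$ near its boundary. Rotate and expand the normal fibers of $B$ so that $\mathcal W^0$ meets $N(B)$ in the sets $\tau(\eta_i)\times[0,1]$. This isotopy preserves $A$ and $B$. Its effect on the boundary collars can be undone at the end by an isotopy supported near $A\cup B$, away from $K$.

Start with $\tau\times\mathrm{id}$ on $N(B)$. It extends to a homeomorphism between regular neighborhoods of $N(B)\cup\mathcal V$ and $N(B)\cup\mathcal W^0$, respecting $A$ and the disks. Each of these is again a tubular neighborhood of $B$. Outside it, $A$ is a single disk with $n$ fingers running to the boundary.

Extend the map over a neighborhood of that disk, matching the feet of the fingers. What remains on each side is a 4-ball, by the Schoenflies theorem, so the map extends over $Y^0$. The two families of finger arcs now agree near their ends and lie in a 4-ball. Hence they are isotopic, and their normal fields are homotopic because $\pi_1(S^2)=0$.

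We obtain a homeomorphism $\psi$ of $(Y^0,A,B)$ with $\psi\mathcal V=\mathcal W^0$ that equals $\tau\times\mathrm{id}$ on $N(B)$. It is the identity on $D\times D^2$, which contains $K$ and the summands. So it defines a homeomorphism of $Y$ rel. $\partial$.

*The map $\psi_B$.* It is supported in the exterior of $\Omega\times S^1$ in $Y^0_B=S^4$. This exterior is $S^2\times D^2$, so $\psi_B$ is trivial by (OP).

*The map $\psi_A$.* Let $Q=(D\times D^2)\setminus\mathring N(A)$. This is a regular neighborhood of a wedge of meridians of $A$. The map $\psi_A$ is supported in the exterior $C\cong\natural\,S^2\times D^2$ of $Q$ in $Y^0_A=S^4$. By (OP), it suffices to show that its variation on $C$ vanishes.

The group $H_2(C,\partial C)$ is generated by chains $c$ bounded by the meridians in $Q$. We can choose these chains disjoint from $A\cup B$. The cycle $\psi c-c$ then misses $A\cup B$ and the interior of $D\times D^2$.

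Each meridian in $Q$ can be moved within $D\times D^2$ to the boundary of an arbitrarily thin $N(A\cup B)$. By (3.2), it bounds a chain there, and this chain misses $\psi c-c$. So $\psi c-c$ has zero linking number with all of $H_1(Q)$. By Alexander duality, it vanishes in $H_2(C)$. ∎

### 4.3. Destabilization

**Theorem 4.4.** *Any two complete systems for a configuration satisfy $h_{\mathcal V}\equiv h_{\mathcal W}$.*

*Proof.* We induct on $n$; the case $n=0$ is trivial.

Suppose first that $V_1$ and $W_1$ agree near their boundaries. Proposition 4.2 and (3.1) let us assume that $V_1=W_1$. After the Whitney move on this disk, the induction hypothesis applies.

By Proposition 4.3, we conclude that $h_{\mathcal V}\equiv h_{\mathcal W}$ whenever the arcs on $B$ agree or differ by an elementary half twist. By symmetry, the same holds when the arcs on $A$ agree.

By Lemma A.1, all choices of disjoint arcs on $A$ and on $B$ inducing the same pairing, compatible with signs and labels, come from complete systems. Any two such pairings differ by transpositions of points with the same sign and label. Each transposition is induced by an elementary half twist. So we may assume that $\mathcal V$ and $\mathcal W$ induce the same pairing. Now compare both with a system having the arcs of $\mathcal V$ on $B$ and those of $\mathcal W$ on $A$. ∎

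**Theorem 4.5** (Destabilization). *Let $\phi$ be a homeomorphism of $X$ that fixes $\partial X$ and a 4-ball. If $\phi\#\mathrm{id}$ is trivial on $Y=X\#(S^2\times S^2)$, then $\phi\in\mathcal S(X)$.*

*Proof.* Let $A_0,B$ be the factor spheres. Call a configuration $(A,B)$ *reducible* if it has a complete system $\mathcal V$ after some finger moves of $A$ through $B$. In that case, let $h_A\colon Y_A\to Y_B$ be transport along the finger moves followed by $h_{\mathcal V}$.

A further finger move can be made disjoint from $\mathcal V$. Adding its Whitney disk to $\mathcal V$ gives the same $h_A$. Any two sequences of finger moves have a common continuation, since their arcs can be made disjoint. By Theorem 4.4, $h_A$ is therefore well defined modulo $\mathcal S$.

The same observations show that reducibility is preserved by finger moves and Whitney moves, and that $h_A$ is compatible with their transport. By naturality, this also holds for isotopies preserving $B$.

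An isotopy from the identity to $\phi\#\mathrm{id}$ moves $A_0$ through a loop whose transport is $\phi$. By Lemma A.3, we can replace this loop by a sequence of the moves just listed. Hence $h_{A_0}\phi\equiv h_{A_0}$. ∎

## 5. Mapping classes and knotted handlebodies

*Proof of Theorem 1.3.* The map $H_2(Z_g;\Lambda)\to H_2(Z_g,\partial Z_g;\Lambda)$ is $1-t$ times an isomorphism. For $\phi\in\mathcal M(Z_g)$, the map $\phi_*-\mathrm{id}$ factors through it, so $\phi_*\in\Gamma_g$.

By [CP, Theorem 3.12], an isometry is induced by a homeomorphism rel. $\partial$ if it induces the identity on $\operatorname{coker}\lambda=H_1(\partial Z_g;\Lambda)$. This is the condition defining $\Gamma_g$, so the map is onto.

Suppose $\phi_*=\mathrm{id}$. By Lemma B.1, for some $r\geq 1$ the map $\phi\#\mathrm{id}$ on $X_{g,r}$ is isotopic to a diffeomorphism. By Lemma B.2, this diffeomorphism becomes trivial after isotopy and further stabilization.

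Proposition 2.3 says that $\mathcal S(X_{g,j})$ is trivial for all $j\ge1$. Removing one summand at a time with Theorem 4.5, we find first that $\phi\#\mathrm{id}$ is trivial, and then that $\phi\in\mathcal S(Z_g)$. Proposition 2.3 finishes the proof. ∎

We turn to handlebodies. A thickened handlebody in $S^4$ is a neighborhood of a graph, so every handlebody is ambiently isotopic to the standard one if its boundary may move. We can therefore assume that $H_0=H$.

**Lemma 5.1.** *If $H'$ has the same boundary and compressing curves as $H$, then it is isotopic rel. $K$ to $\phi(H)$ for some $\phi\in\mathcal M(Z_g)$.*

*Proof.* Both handlebodies induce the Seifert framing of $K$, so we may assume that they agree near $K$. The identity near $K$ extends to a homeomorphism $H\to H'$, and then to thickenings of $H$ and $H'$ containing $N(K)$.

A handlebody can be squeezed into any neighborhood of its boundary. So these two embeddings of the thickened handlebody are isotopic. The end of an ambient isotopy between them is the required $\phi$. ∎

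**Lemma 5.2.** *Homotopic handlebodies have the same lattice pair.*

*Proof.* The homotopy is proper in $S^4\setminus K$. Extend it to a proper homotopy from the identity of $S^4\setminus K$ to a map $q$ with $q(\operatorname{int}H_0)=\operatorname{int}H_1$. Lift it to the universal cover $\widetilde Z$. Let $\widetilde H_0,\widetilde H_1$ be corresponding lifts, with positive halves $\widetilde Z_0^+,\widetilde Z_1^+$. By duality,
$$P_+(H_i)=H_c^2(\widetilde Z,\widetilde H_i)\frown[\widetilde Z_i^+],$$
where the brackets denote the locally finite fundamental class.

The lifted map $q$ has degree one. For a point $z$, the compact set $q^{-1}(t^nz)$ lies in $\widetilde Z_0^+$ for $n\gg0$ and misses it for $n\ll0$. So $q_*[\widetilde Z_0^+]=[\widetilde Z_1^+]$.

Since $q$ acts as the identity on $H_2$, naturality of the cap product gives $P_+(H_1)\subset P_+(H_0)$. The reverse inclusion and the statement for $P_-$ follow in the same way. ∎

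**Lemma 5.3.** *The stabilizer in $\Gamma_g$ of the lattice pair of $H$ is $\Delta_g$. Every element of $\Delta_g$ is induced by a homeomorphism preserving the isotopy class of $H$.*

*Proof.* Cutting $Z_g$ along $H$ gives $\natural^gS^2\times D^2$, whose second homology has basis $e_1,\dots,e_g$. Each lift of $f_i$ crosses one lift of $H$. By Mayer–Vietoris,
$$P_+=\langle t^ne_i,\ t^{n+1}f_i: n\ge0\rangle_{\mathbb Z},\qquad P_-=\langle t^ne_i,\ t^nf_i:n<0\rangle_{\mathbb Z}.$$

After multiplication by a power of $t$, an element $T$ of the stabilizer preserves both groups. It then preserves
$$P_+\cap tP_-=\langle e_i\rangle_{\mathbb Z},\qquad t^{-1}P_+\cap tP_-=\langle t^{-1}e_i,e_i,f_i\rangle_{\mathbb Z}.$$
The congruence modulo $1-t$ forces $Te_i=e_i$ and $Tf_i=f_i+(1-t^{-1})\sum_jn_{ij}e_j$ with $n_{ij}\in\mathbb Z$. The equation $\lambda(Tf_i,Tf_j)=0$ says that $n_{ij}+n_{ji}=0$.

Conversely, these maps are induced by products of barbells $\beta(e_i,e_j)$ disjoint from $H$. The scalar $t^{\pm1}$ is induced by the meridional boundary twist $\rho$, which is isotopic to the identity in $S^4$ rel. $K$. ∎

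*Proof of Theorem 1.1 and Corollary 1.4.* Clearly (1) implies (2). Lemma 5.2 shows that (2) implies (3).

By Lemma 5.1, it remains to consider the handlebodies $\phi(H)$. By Lemma 5.3, the lattice pair of $\phi(H)$ determines, and is determined by, the coset $\phi_*\Delta_g$. Every coset occurs, by Theorem 1.3.

If $\phi$ and $\phi'$ give the same coset, Lemma 5.3 shows that $\phi'(H)$ is isotopic to $\phi\psi(H)$ for some $\psi$ acting trivially on $\pi_2$. By Theorem 1.3, the class of $\psi$ is trivial if $g\ge2$, and it takes at most four values if $g=1$. ∎

*Proof of Corollary 1.5.* The proof of Lemma 5.1 shows that the two balls differ by some $\phi\in\mathcal M(Z_0)$. Stabilize inside a neighborhood of their boundary on which $\phi$ is the identity. The resulting homeomorphism of $Z_2$ fixes the spheres $e_i,f_i$ and their whiskers. It is trivial by Theorem 1.3. ∎

**Remark 5.4.** Isotopy in $S^4$ is strictly finer than isotopy in $B^5$. Consider the barbell on two parallel copies of $e_1$ with bar $t^k$, where $k\ge1$. It takes the standard solid torus to one that is standard in $B^5$ [KNT, proof of Lemma 5.3]. By (2.1), it sends $f_1$ to $f_1+(1-t^{-1})(t^k-t^{-k})e_1$. These maps lie in distinct cosets of $\Delta_1$, so the solid tori are pairwise non-isotopic in $S^4$.

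## Appendix A. Whitney moves

The first two lemmas are standard arguments of Casson and Freedman–Quinn, stated in the form we need.

**Lemma A.1.** *Let $M$ be a spin 4-manifold with fundamental group trivial or $\mathbb Z$. Let $P,Q$ be transverse embedded surfaces whose union has complement with the same fundamental group as $M$. Then any family of disjoint Whitney circles for $P\cap Q$ that are null-homotopic in $M$ bounds disjoint framed embedded Whitney disks, with interiors missing $P\cup Q$.*

*Boundary collars can be prescribed, provided they extend to framed disks in some $M\#r(S^2\times S^2)$.*

*Proof.* Choose immersed disks with interiors in the complement of $P\cup Q$. Correct their framings by boundary twists. If collars are prescribed, the framing errors are even because the stabilized manifold is spin, and we use interior twists instead.

The Clifford torus at a corner of a disk meets that disk once and misses the others. It is $\pi_1$-trivial in the complement, so it defines a spherical class there. These classes have vanishing equivariant intersections, since the tori can be pushed off each other. Their self-intersection numbers vanish too, since $\pi_1$ has no 2-torsion.

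For these fundamental groups, the disk embedding theorem [FQ, 5.1A] replaces immersed disks having such algebraic duals by disjoint embedded disks with the same framed boundaries. ∎

**Lemma A.2.** *Let $M$ be a compact spin 4-manifold with $\pi_1M=\mathbb Z$. Let $W$ be a properly embedded disk, and let $C=C_1\sqcup\dots\sqcup C_m$ be properly embedded disks with $\partial C\cap\partial W=\emptyset$. Assume that:*

1. *$M\setminus W$ and $M\setminus C$ have fundamental group $\mathbb Z$;*
2. *$\lambda(W,C_j)=0$ for all $j$;*
3. *intersection with $W,C_1,\dots,C_m$ maps $\pi_2M$ onto $\Lambda^{m+1}$.*

*Then $W$ is isotopic rel. $\partial$ to a disk disjoint from $C$.*

*Proof.* Make $W$ transverse to $C$, and let $L$ be the kernel of $\pi_1(M\setminus(W\cup C))\to\mathbb Z$. Its abelianization is the cokernel of the map in (3), so $L$ is perfect.

By (1), $L$ is normally generated by a meridian of $W$, and also by the meridians of $C$. Hence $L=[L,L]$ is normally generated by finitely many commutators of conjugates of these two kinds of meridian. Each such commutator is killed by a finger move of $W$ through $C$.

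After these finger moves, pair the intersection points using (2). Apply Lemma A.1 and perform the Whitney moves. ∎

**Lemma A.3.** *Suppose $(A,B)$ and $(A',B)$ are configurations, and $A_s$ is an ambient isotopy from $A$ to $A'$. Then some sequence of finger moves, Whitney moves and isotopies preserving $B$ leads from $A$ to $A'$ and has the same transport.*

*Proof.* For each $s_0$, choose an embedded product $P\cong S^2\times I$ from $A_{s_0}$ to a parallel sphere $A^+$. For $s$ near $s_0$, the isotopy can be extended so that it is constant near $A^+$. It carries $P$ to a product $P_s$. By naturality, transport from $A_{s_0}$ to $A_s$ equals transport across $P$ followed by transport back across $P_s$. By compactness, the whole transport is given by a finite chain of products.

Make the intermediate spheres transverse to $B$, moving the adjacent products with them. Then make each product $P$ transverse to $B$ by an isotopy preserving its ends. Neither operation changes the composite transport.

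In a neighborhood $P\times\mathbb R$, the sphere $B$ is now the product of $\mathbb R$ with a tame 1-manifold in $P$. Choose the product structure on $P$ so that this 1-manifold is smooth and the height function is Morse on it. This choice does not affect transport, because a neighborhood of $P$ is a tubular neighborhood of either end.

As we move through the level spheres, minima are finger moves and maxima are Whitney moves. Between them, the motion is induced by isotopies preserving $B$. ∎

## Appendix B. The stable isotopy

We use two facts about compact simply connected 4-manifolds with connected boundary.

- **(a)** If the Kirby–Siebenmann invariant $\mathrm{ks}$ vanishes, a smooth structure on a boundary collar extends after stabilization [FQ, 8.6].
- **(b)** A homeomorphism between smooth such manifolds that is smooth near the boundary becomes isotopic rel. $\partial$ to a diffeomorphism after stabilization.

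For (b), the Casson–Sullivan invariant lies in the zero group. So the map is stably pseudo-isotopic to a diffeomorphism ([FQ, 8.6], [Gal, Proposition 2.27]). Pseudo-isotopy implies isotopy in the simply connected case [Q], [GGHKP].

**Lemma B.1.** *If $\phi\in\mathcal M(Z_g)$ acts trivially on $\pi_2$, then $\phi\#\mathrm{id}$ is isotopic rel. $\partial$ to a diffeomorphism of some $X_{g,r}$. Here the sums are taken in a collar on which $\phi$ is the identity.*

*Proof.* Let $\mathfrak s_0$ be the standard smooth structure, and let $\mathfrak s_1=\phi_*\mathfrak s_0$. The handlebody $H'=\phi(H)$ is smooth for $\mathfrak s_1$, and its exterior $C$ is simply connected. Choose a connected $\mathfrak s_0$-smooth hypersurface $L\subset C$ with boundary parallel to $\partial H'$. It cuts $C$ into pieces $C_1,C_2$.

We claim that $\mathrm{ks}(C_1)=\mathrm{ks}(C_2)=0$. Their sum is $\mathrm{ks}(C)=0$. For $n\gg0$, let $R$ be the region of the universal cover between $\widetilde H$ and $t^n\widetilde H'$. The union of $R$ with the adjacent lift of one $C_i$ is smooth. So it suffices to show that $\mathrm{ks}(R)=0$.

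By Mayer–Vietoris, $H_2(R)=P_+\cap t^n\phi_*P_-$. Since $\phi_*=\mathrm{id}$, the intersection form of $R$ is the same as for $\phi=\mathrm{id}$, and so it has signature zero. Moreover $R$ is spin, with boundary $\#^gS^1\times S^2$. Hence $\mathrm{ks}(R)=\operatorname{sign}(R)/8=0$.

Choose smooth circles normally generating $\pi_1C_1$ and $\pi_1C_2$. They are null-homotopic in $C$. Move them to small circles near $\partial Z_g$ by a smooth isotopy of the interior of $C$, carrying $L$ along. Surgery on them is a stabilization. Afterwards $C_1$, $C_2$ and the complement of $L$ are all simply connected.

By (a), after further stabilization there is a smooth structure $\mathfrak s_2$ that agrees with $\mathfrak s_1$ near $H'$ and with $\mathfrak s_0$ near $L$. Apply (b) to the complement of $H'$, and then to the complement of $L$. This shows that $\mathfrak s_1$, $\mathfrak s_2$ and $\mathfrak s_0$ are stably isotopic, which is the claim. ∎

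For closed manifolds, results close to the next lemma appear in [SW] and [KK].

**Lemma B.2.** *Let $\phi$ be a diffeomorphism of $X$ rel. $\partial$ that acts trivially on $\pi_2$. After an isotopy and stabilization, $\phi$ becomes smoothly trivial.*

*Proof.* Gabai proved that a diffeomorphism of a compact oriented 4-manifold with free fundamental group is stably isotopic to the identity if it is smoothly pseudo-isotopic to the identity [Gab, Theorem 2.5 and Remark 2.10]. We construct a pseudo-isotopy.

The manifold $X$ has only 0-, 1- and 2-handles, and $X\simeq S^1\vee\bigvee^mS^2$. Glue two copies of $X\times I$ along their boundaries, using $\phi$ on $X\times1$ and the identity elsewhere. Call the result $M$. It is obtained from $X\times I$ by adding handles of index at least three, so it is spin and $\pi_1M=\mathbb Z$.

The module $\pi_2M$ is the cokernel of the variation $H_2(X,\partial X;\Lambda)\to H_2(X;\Lambda)$. The variation vanishes on the image of $H_2(X;\Lambda)$, which has torsion cokernel, so it is zero. Thus $\pi_2M\cong\pi_2X\cong\Lambda^m$.

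We next identify $M$. The map $H^2(M;\Lambda)\to\operatorname{Hom}_\Lambda(\pi_2M,\Lambda)$ is onto, so a basis of $\pi_2M$ has algebraic duals. Surgery on this basis therefore gives a homotopy $S^1\times S^4$. That manifold is diffeomorphic to $S^1\times S^4$ ([Sha]; see also [KS, Theorem 4]). So $M$ bounds a manifold $W$ obtained from $S^1\times D^5$ by adding $m$ 3-handles.

The surjection $\Lambda^m\cong H_3(W,M;\Lambda)\to H_2(M;\Lambda)\cong\Lambda^m$ is an isomorphism. Hence the intersection form of $W$ vanishes. Since $\mathbb Z$ has no 2-torsion, the Whitney trick represents a basis of $\pi_3W$ by disjoint embedded spheres. Their normal bundles are trivial, as $\pi_2SO(3)=0$.

We obtain a copy of $(S^1\times D^5)\,\natural\,m(S^3\times D^3)$ in $W$ whose complement is an h-cobordism. Since $\operatorname{Wh}(\mathbb Z)=0$,
$$M\cong (S^1\times S^4)\,\#\,m(S^2\times S^3)=\partial W',\qquad W'=(S^1\times D^5)\,\natural\,m(S^2\times D^4).$$

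The inclusion of either half $X\times I$ of $M$ into $W'$ is an isomorphism on $\pi_1$ and $\pi_2$. Both spaces have the homotopy type of 2-complexes, so it is a homotopy equivalence. Thus $W'$ is a 6-dimensional s-cobordism rel. $\partial$ between the two halves. A product structure on it gives a pseudo-isotopy from the identity to $\phi$. ∎

## References

[BG1] R. Budney and D. Gabai, *Knotted 3-balls in $S^4$*, arXiv:1912.09029.

[BG2] R. Budney and D. Gabai, *On the automorphism groups of hyperbolic manifolds*, Int. Math. Res. Not. (2025), rnaf083.

[Cha] J. C. Cha, *Topological mapping class groups of non-simply connected 4-manifolds*, arXiv:2610.26400.

[CK] J. C. Cha and B. Kim, *Light bulb smoothing for topological surfaces in 4-manifolds*, J. Eur. Math. Soc. (2025), arXiv:2303.12857.

[CP] A. Conway and M. Powell, *Embedded surfaces with infinite cyclic knot group*, Geom. Topol. 27 (2023), arXiv:2009.13461.

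[EK] R. Edwards and R. Kirby, *Deformations of spaces of imbeddings*, Ann. of Math. 93 (1971).

[FQ] M. Freedman and F. Quinn, *Topology of 4-manifolds*, Princeton University Press, 1990.

[Gab] D. Gabai, *3-spheres in the 4-sphere and pseudo-isotopies of $S^1\times S^3$*, arXiv:2212.02004.

[GGHKP] D. Gabai, D. Gay, D. Hartman, V. Krushkal and M. Powell, *Pseudo-isotopies of simply connected 4-manifolds*, Forum Math. Pi 14 (2026), e9.

[Gal] D. Galvin, *The Casson–Sullivan invariant for homeomorphisms of 4-manifolds*, arXiv:2405.07928.

[Gay] D. Gay, *Diffeomorphisms of the 4-sphere, Cerf theory and Montesinos twins*, arXiv:2102.12890.

[HKM] M. Hughes, S. Kim and M. Miller, *Knotted handlebodies in the 4-sphere and 5-ball*, arXiv:2111.13255.

[KNT] S. Kim, G. Nahm and A. Tatsuoka, *Knotting and linking in 4 and 5 dimensions from barbell diffeomorphisms*, arXiv:2603.20130.

[KT] D. Kosanović and P. Teichner, *A space level light bulb theorem in all dimensions*, Comment. Math. Helv. 99 (2024).

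[KK] M. Krannich and A. Kupers, *A note on homotopy and pseudoisotopy of diffeomorphisms of 4-manifolds*, arXiv:2402.16167.

[KS] M. Kreck and Y. Su, *On 5-manifolds with free fundamental group and simple boundary links in $S^5$*, arXiv:1602.01943.

[OP] P. Orson and M. Powell, *Mapping class groups of simply connected 4-manifolds with boundary*, arXiv:2207.05986.

[Per] B. Perron, *Pseudo-isotopies et isotopies en dimension quatre dans la catégorie topologique*, Topology 25 (1986).

[Q] F. Quinn, *Isotopy of 4-manifolds*, J. Differential Geom. 24 (1986).

[Sha] J. Shaneson, *Embeddings with codimension two of spheres in spheres and h-cobordisms of $S^1\times S^3$*, Bull. Amer. Math. Soc. 74 (1968).

[SW] R. Stong and Z. Wang, *Self-homeomorphisms of 4-manifolds with fundamental group $\mathbb Z$*, Topology Appl. 106 (2000).
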